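\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title[Generic points and divergent trajectories]{Generic Points and Divergent Trajectories in Arithmetic Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ be a diagonalizable element acting on a noncompact irreducible arithmetic quotient $G/\Gamma$. For every invariant measure $\mu$ of mass $|\mu|\le1$, the $\mu$-generic points on any unstable leaf have dimension $h(\mu)+(1-|\mu|)h_\infty$ in the metric defined by the dynamics. We give the constant $h_\infty$ in closed form in terms of root data. It is the sharp constant in the inequality relating entropy to escape of mass. When the $\Q$-rank is at least two, it is also the dimension of the set of divergent trajectories. As an application, the singular symmetric $n\times n$ matrices have Hausdorff dimension $n^2/2$ for $n\ge2$.
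\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbf G$ be a simply connected semisimple $\Q$-group, almost simple over $\Q$ and of $\Q$-rank $r\ge1$. Put $G=\mathbf G(\R)$, let $\Gamma\subset\mathbf G(\Q)$ be an arithmetic subgroup, and let $X=G/\Gamma$. This space has finite volume and is not compact. By Margulis' arithmeticity theorem these spaces include, up to finite covers, all quotients by irreducible nonuniform lattices in real rank at least two.

Let $\mathfrak a$ be the Lie algebra of a maximal $\R$-split torus, $W$ its Weyl group and $\rho$ the half-sum of the positive roots, with multiplicities. Fix a dominant vector $H\ne0$ in $\mathfrak a$ and let $a=\exp H$ act on $X$. Let $U$ be the unstable subgroup of $a$, which corresponds to the roots with $\alpha(H)>0$.

Write $\mathcal M(X)$ for the measures on $X$ of mass $|\mu|\le1$, with the topology of convergence on $C_0(X)$, and $\mathcal M(X,a)$ for the invariant ones. Put $\Delta_{x,n}=\frac1n\sum_{j=0}^{n-1}\delta_{a^jx}$. The $\mu$-generic points and the divergent points on the unstable leaf of $x$ are parametrized by
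\[
G_\mu(x)=\{u\in U:\Delta_{ux,n}\to\mu\},\qquad
\Div(x)=\{u\in U:a^nux\to\infty\}.
\]
Thus $G_0(x)$ describes the points that diverge on average, and it contains $\Div(x)$.

We measure these sets as follows. Let $d$ be a right invariant Riemannian distance on $U$, let $|u|=d(u,e)$, and put $d_n(u,u')=d(a^nua^{-n},a^nu'a^{-n})$. An \emph{$n$-ball} is a $d_n$-ball of radius one. For $E\subset U$, let $\dim_aE$ be the infimum of those $s>0$ for which $E$ has covers by $n_j$-balls with $\sum_je^{-sn_j}$ arbitrarily small. Then $\dim_aU=2\rho(H)$, and $\dim_a/2\rho(H)$ is the Billingsley dimension defined by Haar measure. If $1$ is the only positive eigenvalue of $\ad H$, then $\dim_a$ is the usual Hausdorff dimension.

Let $\mathbf P_1,\dots,\mathbf P_r$ be the standard maximal rational parabolic subgroups, and let $\rho_i$ be the half-sum of the roots in the unipotent radical of $\mathbf P_i$ (see Section 2.1). Let $\Pi$ be the convex hull of the orbit $WH$, and define
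\begin{equation}\label{hinf}
h_\infty=\rho(H)+\max\bigl\{\rho(Y):Y\in\Pi,\ \rho_i(Y)=0\text{ for some }i\bigr\}.
\end{equation}
For $\mu\in\mathcal M(X,a)$ let $h(\mu)$ be $|\mu|$ times the entropy of $\mu/|\mu|$, with $h(0)=0$, and put
\[
h^*(\mu)=h(\mu)+(1-|\mu|)h_\infty .
\]

\begin{theorem}\label{generic}
For all $\mu\in\mathcal M(X,a)$ and $x\in X$ we have $\dim_aG_\mu(x)=h^*(\mu)$.
\end{theorem}

\begin{theorem}\label{divergent}
If $r\ge2$, then $\dim_a\Div(x)=h_\infty$ for all $x\in X$.
\end{theorem}

Two examples illustrate \eqref{hinf}. For $\mathrm{SL}_2(\R)/\mathrm{SL}_2(\Z)$ the only admissible $Y$ is $0$, so $h_\infty$ is half of the full dimension. This is the constant $\frac12$ familiar from continued fractions. Here $\Div(x)$ is countable, so Theorem \ref{divergent} needs its hypothesis. For $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$, the codimension $2\rho(H)-h_\infty$ is the sum of the positive entries of $H$ (Section 6).

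The proofs run as follows. An orbit stays in the cusp attached to $\mathbf P_i$ as long as a certain lattice vector is short. The probability of this event is governed by spherical functions, and its exponent is given by the linear program in \eqref{hinf}. The optimum lies on an edge of $\Pi$, so optimal excursions can be built by a computation in rank one. To link excursions without returning to a fixed compact set, we steer the orbit along rational flats. For the upper bound, the difficulty is that an orbit may alternate between different parabolic subgroups. We show that it gains nothing by doing so. This is done by an $L^2$ estimate, except for the rational root systems $A_r$ and $E_6$, where we use a height function.

The study of the size of generic sets goes back to Bowen \cite{Bow}. For compact systems with specification the answer is the entropy \cite{FLP,PS}. Without compactness a contribution from infinity appears. It was found for the Gauss map by Fan, Jordan, Liao and Rams \cite{FJLR}, and for the countable full shift with a Gibbs metric by Fan, Li and Ma \cite{FLM}, whose formula is our starting point. Iommi, Todd and Velozo \cite{ITV} relate entropy at infinity to escape of mass for countable Markov shifts.

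On homogeneous spaces the contribution from infinity has been studied in its own right. Dani \cite{Dani} identified singular matrices with divergent trajectories. Their dimension was computed by Cheung \cite{Che} for pairs and by Cheung and Chevallier \cite{CC} for vectors. For matrices the upper bound is due to Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and the lower bound to Das, Fishman, Simmons and Urba\'nski \cite{DFSU}. Solan \cite{Sol} treated general diagonal flows on the space of lattices, in a dynamical metric. Inequalities between entropy and escape of mass were obtained in real rank one \cite{ELMV,EKP,KP}, for Hilbert modular spaces \cite{Kad}, and for the space of lattices \cite{EK,KKLM,Mor}. For a general quotient, Guan and Shi \cite{GS} proved that the points divergent on average do not have full dimension. To our knowledge no exact value was known in this generality.

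We borrow several ideas. The height function is modelled on those of \cite{EMM,KKLM}, and the dual form of \eqref{hinf} is in the spirit of Mor's linear functionals \cite{Mor}. The $L^2$ estimate is a form of Herz's majorization principle \cite{Herz}. Linking through rational subspaces goes back to Khintchine and to \cite{Dani,Che}. Orbit segments are glued as in \cite{KM,PS,FLM}.

Here are two applications.

\begin{theorem}\label{escape}
If invariant probability measures $\mu_n$ converge to $\mu\in\mathcal M(X,a)$, then
\[
\limsup_{n\to\infty}h(\mu_n)\le h(\mu)+(1-|\mu|)h_\infty .
\]
For every $\mu\in\mathcal M(X,a)$, equality holds for some such sequence.
\end{theorem}

A real $n\times n$ matrix $B$ is \emph{singular} if, for every $\eps>0$ and all large $T$, there are $p,q\in\Z^n$ with $0<\|q\|\le T$ and $\|Bq-p\|\le\eps/T$.

\begin{theorem}\label{symmetric}
For $n\ge2$, the singular symmetric $n\times n$ matrices form a set of Hausdorff dimension $n^2/2$.
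\end{theorem}

When $a$ has several expansion rates, $\dim_a$ differs from the Hausdorff dimension for a Riemannian metric. We do not determine the latter; see \cite{LSST} for a known case.

Section 2 collects facts on reduction theory, spherical functions and root systems. Excursions are constructed in Section 3. The lower bounds are proved in Section 4, the upper bound in Section 5, and the applications in Section 6.

\section{Preliminaries}

\subsection{Notation}
Let $\mathbf S$ be a maximal $\Q$-split torus, $\mathbf M$ its centralizer, and $\mathbf P_0=\mathbf M\mathbf N_0$ a minimal rational parabolic subgroup. Italic letters denote groups of real points. Conjugating $a$ changes none of our statements. So we assume that $\mathfrak s=\operatorname{Lie}S$ lies in $\mathfrak a$, and that the Iwasawa decomposition $G=KAN$ for the positive chamber satisfies $N_0\subset N\subset P_0$. Norms and metrics come from the Cartan involution. Define $\sigma:G\to\mathfrak a$ by $g\in K\exp(\sigma(g))N$.

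The roots of $\mathfrak s$ form an irreducible system, with simple roots $\alpha_1,\dots,\alpha_r$ and Weyl group $W_\Q$. We write $Z^+$ for the dominant $W_\Q$-conjugate of $Z$. Linear forms on $\mathfrak s$ are extended by zero on $\mathfrak s^\perp\subset\mathfrak a$. For a $\Q$-subgroup $\mathbf L$, let $L^1\subset L$ be the subgroup on which all rational characters have modulus one. Then $\exp\mathfrak s^\perp\subset M^1$. The determinant on a root space is a rational character of $\mathbf M$, so for $Y\in\mathfrak a$
\begin{equation}\label{mean}
\alpha_j(Y)\text{ is the mean eigenvalue of $\ad Y$ on the root space of }\alpha_j .
\end{equation}

Let $\mathbf P_i\supset\mathbf P_0$ be the maximal parabolic subgroup attached to $\alpha_i$, and $\mathfrak n_i$ the Lie algebra of its unipotent radical. The form $\rho_i$ is a positive multiple of the $i$-th fundamental weight of $\mathfrak s$. Since $P_i$ is proper in each simple factor of $G$, we have $\rho_i(Y)>0$ for every dominant $Y\neq0$ in $\mathfrak a$. Hence the orthogonal projection $H'$ of $H$ to $\mathfrak s$ is nonzero, and it is dominant by \eqref{mean}. Put
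\[
\beta=h_\infty-\rho(H),\qquad c=\rho(H)-\beta=2\rho(H)-h_\infty .
\]

Let $Q$ be the parabolic subgroup of $G$ given by the roots with $\alpha(H)\le0$. Multiplication maps $Q\times U$ diffeomorphically onto an open dense subset of $G$. Conjugation by $a$ does not expand $Q$, and $d_{n+1}\ge\theta d_n$ for some $\theta>1$. An $n$-ball has volume $\asymp e^{-2\rho(H)n}$. A subset of $U$ is \emph{$n$-separated} if its points are at mutual $d_n$-distance greater than one. The separation can be raised to any fixed constant by keeping a fixed proportion of the points.

Unless stated otherwise, bounded sets and the constants in $C$, $O(\cdot)$, $\ll$ and $\asymp$ depend only on $X$ and $a$.

\subsection{Reduction theory}
We use the following facts from \cite{Bor}. For $\phi\in\mathbf G(\Q)$, the group $\phi\Gamma\phi^{-1}$ meets $P_i^1$ in a lattice, and it meets $M^1$ and $P_0^1$ in cocompact lattices. The sets $\Gamma\backslash\mathbf G(\Q)/\mathbf P_i(\Q)$ are finite. Every $x\in X$ can be written as
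\begin{equation}\label{siegel}
x=k\exp(-Z)p\phi\Gamma,\qquad k\in K,\ p\in P_0^1,\ Z\in\mathfrak s,\ \min_j\alpha_j(Z)\ge-C,
\end{equation}
with $\phi$ in a fixed finite subset of $\mathbf G(\Q)$.

Let $v_i$ be a rational generator of the top exterior power of $\mathfrak n_i$, and let $V_i$ be the span of $Gv_i$. Fix a $\Gamma$-invariant lattice in $V_i(\Q)$. Let $\mathcal V_i$ be the set of its primitive vectors, up to sign, that lie on the lines $\gamma\R v_i$ with $\gamma\in\mathbf G(\Q)$. This set is a finite union of $\Gamma$-orbits. Let $\Gamma_v$ be the stabilizer of $v\in\mathcal V_i$. Define a Lipschitz map $Z:X\to\mathfrak s$ by
\[
e^{-2\rho_i(Z(g\Gamma))}=\min_{v\in\mathcal V_i}\|gv\|\qquad(1\le i\le r).
\]

\begin{lemma}\label{reduction}
Let $x=g\Gamma=b\exp(-Z)p\phi\Gamma$, where $Z\in\mathfrak s$, $b$ is bounded and $\phi$ lies in a fixed finite subset of $\mathbf G(\Q)$.
\begin{enumerate}
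\item[(i)] If $p\in P_0^1$ and $\min_j\alpha_j(Z)\ge-C$, then $Z(x)=Z+O(1)$. Moreover, all $v\in\mathcal V_i$ but one satisfy $\|gv\|\gg e^{\alpha_i(Z)-2\rho_i(Z)}$.
\item[(ii)] If $p\in M^1$, then $Z(x)=Z^++O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we may take $p$ bounded, by cocompactness. Then $\exp(-Z)p\exp(Z)$ is bounded and can be absorbed in $b$. So assume $g=b\exp(-Z)\phi$.

(i) The weight $2\rho_i$ of $\mathfrak s$ in $V_i$ has weight space $\R v_i$. Every other weight is $2\rho_i-\sum n_j\alpha_j$ with all $n_j\ge0$ and $n_i\ge1$. The weight spaces are rational, and the vectors $\phi v$ lie in a fixed rational lattice. Exactly one of them lies on $\R v_i$, and for it $\|gv\|\asymp e^{-2\rho_i(Z)}$. Each of the others has a component of size $\gg1$ in another weight space.

(ii) Write $\exp(-Z)=w^{-1}\exp(-Z^+)w$, where $w\in\mathbf G(\Q)$ represents an element of $W_\Q$, and apply (i).
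\end{proof}

In particular $x\mapsto Z(x)$ is proper. We write $D(x)$ for the distance from $Z(x)$ to the line $\R H'$.

\subsection{Spherical functions}
For $\lambda\in\mathfrak a^*$ put $\varphi_\lambda(g)=\int_Ke^{(\lambda-\rho)(\sigma(gk))}dk$. By results of Harish-Chandra \cite[Chapters 3, 4]{GV}, we have $\varphi_{w\lambda}=\varphi_\lambda$ for $w\in W$, $\varphi_\lambda(g^{-1})=\varphi_{-\lambda}(g)$, and
\begin{equation}\label{HC}
\varphi_\lambda(ba^tb')\ll_\lambda t^C\exp\Bigl(t\bigl(\max_\Pi\lambda-\rho(H)\bigr)\Bigr)
\end{equation}
for $t\ge1$ and bounded $b,b'$. Since $\|gv_i\|=e^{2\rho_i(\sigma(g))}\|v_i\|$, every nonzero $v\in\R Gv_i$ satisfies
\begin{equation}\label{eigen}
\int_K\|gkv\|^{-p}\,dk=\varphi_{\rho-2p\rho_i}(g)\,\|v\|^{-p}.
\end{equation}

\subsection{A lemma on root systems}
The next lemma is the reason why alternating between parabolic subgroups gains nothing.

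\begin{lemma}\label{roots}
At least one of the following holds.
\begin{enumerate}
\item[(I)] $\max_\Pi(\rho-\rho_i)\le\beta$ for all $i$.
\item[(II)] There are $p_i>0$ with $\max_\Pi(\rho-2p_i\rho_i)\le\beta$ for all $i$, such that the vector $Z_0\in\mathfrak s$ defined by $2p_i\rho_i(Z_0)=1$ for all $i$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho_0+\rho'$, where $\rho_0$ is the half-sum of the positive roots of $M$ and $\rho'\in\mathfrak s^*$. Each element of $W_\Q$ is induced by an element of $W$ \cite[\S5]{BT}. After multiplying by an element of the Weyl group of $M$, this element fixes $\rho_0$. So the convex set
\[
\mathcal B=\{\lambda\in\mathfrak s^*:\max_\Pi(\rho_0+\lambda)\le\beta\}
\]
is $W_\Q$-invariant. Linear programming duality gives
\begin{equation}\label{dual}
\max\{\rho(Y):Y\in\Pi,\ \rho_i(Y)=0\}=\min_{s\in\R}\max_\Pi(\rho-s\rho_i).
\end{equation}
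Hence $\mathcal B$ meets each line $\rho'+\R\rho_i$.

Let $i\mapsto i^*$ be the opposition involution. The product of the longest element of $W_\Q$ and the longest element of the stabilizer of $\rho_i$ maps
\begin{equation}\label{opp}
\rho'-\rho_i+t\rho_i\longmapsto\rho'-\rho_{i^*}-t\rho_{i^*}.
\end{equation}
By convexity, $\rho'-\rho_i\in\mathcal B$ whenever $i=i^*$. This proves (I) unless the root system is $A_r$, $D_r$ with $r\ge5$ odd, or $E_6$.

In these cases all roots have the same multiplicity. Dividing $\mathcal B$, $\rho'$ and the $\rho_i$ by it, we may assume that $\rho'$ is the sum $\varrho$ of the fundamental weights $\omega_i$. Put $\xi_i(s)=\varrho-(\varrho-s\omega_i)^+$, and compare such forms by their coefficients on the simple roots. These coefficients are concave in $s$. By the usual description of the convex hull of a Weyl orbit,
\[
\varrho-s\omega_1\in\mathcal B\ \text{ and }\ \xi_i(s_i)\ge\xi_1(s)\quad\Longrightarrow\quad\varrho-s_i\omega_i\in\mathcal B .
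\]
For (II) we need such $s_i>0$ with $\sum s_i^{-1}\alpha_i^\vee$ dominant. We use Bourbaki's labels.

\emph{Type $D_r$.} Only the spin nodes have $i\ne i^*$. In standard coordinates, up to order and signs, the vectors $\rho'-\rho_i$ for the first node and for a spin node are
\[
(r-2,r-3,\dots,1,0,0),\qquad
\bigl(\tfrac{r-1}2,\tfrac{r-1}2,\tfrac{r-3}2,\tfrac{r-3}2,\dots,1,1,0\bigr).
\]
The first lies in $\mathcal B$, and its orbit is invariant under all sign changes. It dominates the second term by term, except for a deficit of $1$ in place $r-1$, which is made up in the first place. So the second lies in the convex hull of that orbit, and (I) holds.

\emph{Type $A_{d-1}$.} The $k$ largest coordinates of $\varrho-s\omega_i$ consist of the top $j$ of its first $i$ coordinates and the top $k-j$ of the others, for some $j$. So the coefficient of $\alpha_k$ in $\xi_i(s)$ is
\[
\min_j\bigl[(i-j)(k-j)+s(j-ik/d)\bigr],\qquad\max(0,i+k-d)\le j\le\min(i,k).
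\]
For $i=1$ this equals $\min(k,s)-sk/d$. Hence $\varrho-s\omega_1\in\mathcal B$ for some $s\in[1,d-1]$. If $i\le s$, then
\[
(i-j)(k-j)+sj/i\ge\min(k,s),
\]
because the left side is $s$ when $j=i$ and at least $(k-j)+j$ otherwise. Thus $\xi_i(s/i)\ge\xi_1(s)$. The substitution $(i,k,s)\mapsto(d-i,d-k,d-s)$ preserves $\min(k,s)-sk/d$, and gives $\xi_i(\frac{d-s}{d-i})\ge\xi_1(s)$ for $i\ge s$. Take $s_i^{-1}=\min(\frac is,\frac{d-i}{d-s})$. This is concave in $i$ and vanishes at $0$ and $d$, so (II) holds.

\emph{Type $E_6$.} Here $2\rho_i=n_i\omega_i$ with $(n_i)=(12,11,9,7,9,12)$, and \eqref{opp} maps $\varrho-s\omega_i$ to $\varrho-(n_i-s)\omega_{i^*}$. Applying simple reflections gives the following values, with coefficients on the simple roots:
\begin{align*}
\xi_1(4)&=\omega_2+\omega_5=\tfrac13(7,12,14,21,16,8),\\
\xi_1(5)&=\omega_4+\omega_6=\tfrac13(8,12,16,24,17,10),\\
\xi_1(6)&=\omega_3+\omega_5=(3,4,6,8,6,3),\\
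\xi_2(4)&=\omega_1+\omega_4+\omega_6=(4,5,7,10,7,4),\\
\xi_3(3)=\xi_4(2)=\xi_5(3)&=\omega_2+\omega_3+\omega_5=(4,6,8,11,8,4).
\end{align*}
For some $s$, the set $\mathcal B$ contains $\varrho-s\omega_1$ and $\varrho-(12-s)\omega_6$. Relabelling by the diagram symmetry, assume $s\le6$. As $\omega_1$ is minuscule, $\xi_1$ is affine between consecutive integers. By concavity and the first two lines, we may take $s\in[5,6]$. The last two lines then dominate $\xi_1(s)$. By \eqref{opp} and convexity, $\varrho-s_i\omega_i\in\mathcal B$ for
\[
s_2\in[4,7],\qquad s_3,s_5\in[3,6],\qquad s_4\in[2,5].
\]
Put $y=1/s$ and $z=1/(12-s)$, and take
\[
(s_i^{-1})=\bigl(y,\ \tfrac32z,\ \tfrac12(y+3z),\ 3z,\ 2z,\ z\bigr).
\]
These $s_i$ lie in the stated ranges. The simple roots take the values $\frac32(y-z),0,0,z-\frac y2,0,0$ on $\sum s_i^{-1}\alpha_i^\vee$. They are nonnegative, so (II) holds.
\end{proof}

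\section{The construction of excursions}

A face of $\Pi$ exposed by a dominant form is the convex hull of the orbit of $H$ under the stabilizer of that form. Hence every edge of $\Pi$ is $W$-conjugate to a segment $[H,s_\alpha H]$, where $s_\alpha$ is the reflection in a simple root $\alpha$ of $\mathfrak a$.

\begin{lemma}\label{edge}
If $Y$ lies on an edge of $\Pi$ and $t\ge0$, then
\[
\vol\{k\in K:|\sigma(a^tk)-tY|\le C\}\gg e^{-t(\rho(H)-\rho(Y))}.
\]
\end{lemma}

\begin{proof}
The law of $\sigma(a^tk)$, multiplied by the density $e^{-\rho}$, has Laplace transform $\varphi_\lambda(a^t)$. It is therefore $W$-invariant. So we may assume $Y=H-\tau\alpha^\vee$, with $\alpha$ simple and $0\le\tau\le\alpha(H)$.

Write the group opposite to $N$ as $\bar N=\bar N'\bar N_\alpha$, where $\bar N_\alpha$ corresponds to the roots $-\alpha,-2\alpha$ and $\bar N'$ to the other negative roots. Let $k(\bar n)$ be the $K$-component of $\bar n\in\bar N$. This map sends $e^{-2\rho(\sigma(\bar n))}d\bar n$ to the invariant measure on $K/Z_K(A)$, and
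\[
\sigma(a^tk(\bar n))=\sigma(a^t\bar n)-\sigma(\bar n).
\]
Put $b=\exp(-t\tau\alpha^\vee/2)$. Consider the elements $\bar n=\bar n'b\bar n_0b^{-1}$, where $\bar n'$ and $\bar n_0$ range over fixed compact subsets, with nonempty interior, of $\bar N'$ and $\bar N_\alpha\setminus\{e\}$. They fill a set of volume $\asymp e^{t\tau\rho(\alpha^\vee)}$.

Since $\tau\le\alpha(H)$, the element $a^t\bar na^{-t}$ is bounded. So $\sigma(a^t\bar n)=tH+O(1)$. By the Bruhat decomposition in rank one, $\bar n_0=n_0s_\alpha p_0$ with bounded $n_0\in N_\alpha$ and $p_0\in Z_K(A)AN$. As $bn_0b^{-1}$ is bounded and $bs_\alpha=s_\alpha b^{-1}$, we get $\sigma(\bar n)=t\tau\alpha^\vee+O(1)$. The elements $k(\bar n)$ thus satisfy $\sigma(a^tk)=tY+O(1)$, and they have measure $\asymp e^{-t\tau\rho(\alpha^\vee)}$.
\end{proof}

In this section and the next, we fix an index $i$ and a vertex $Y$ of the polytope $\Pi\cap\ker\rho_i$ with $\rho(Y)=\beta$.

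\begin{lemma}\label{optimum}
The point $Y$ lies on an edge of $\Pi$ on which $\rho_i$ takes negative values. If $r\ge2$, then $\alpha_j(Y)\ne0$ for some $j\ne i$.
\end{lemma}

\begin{proof}
Either $Y$ is interior to an edge on which $\rho_i$ is not constant, or it is a vertex of $\Pi$. In the second case $\rho_i$ decreases along some edge at $Y$. Indeed $\min_\Pi\rho_i<0$, because $\rho_i(H)>0$ and $WH$ has barycentre $0$.

Suppose the second assertion fails. As $\rho_i(Y)=0$, we get $Y\perp\mathfrak s$, and so $\rho_j(Y)=0$ for all $j$. Since $r\ge2$, each simple root $\alpha$ of $\mathfrak a$ satisfies $\rho_j(\alpha^\vee)=0$ for some $j$. Thus $s_\alpha Y$ is admissible in \eqref{hinf}, and maximality gives $\alpha(Y)\ge0$. So $Y$ is dominant with $\rho_i(Y)=0$, which forces $Y=0$ and $\beta=0$. But if $\alpha(H)>0$, a small positive multiple of $\alpha^\vee$ lies in $\Pi$ and is admissible. So $\beta>0$, a contradiction.
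\end{proof}

We identify $G/P_i$ with the orbit of the line $\R v_i$.

\begin{proposition}\label{excursion}
Let $v\in\mathcal V_i$, and let $\mathcal W\subset G/\Gamma_v$ be a relatively compact open set which is mapped onto $G/P_i$ by $g\Gamma_v\mapsto\R gv$. There are a compact set $F\subset X$ and $\eta>0$ such that, for all large $n$, the set
\[
\mathcal W_n=\{g\Gamma_v\in\mathcal W:\ a^ng\Gamma\in F,\ \ \|a^jgv\|\le\|gv\|\text{ for }0\le j\le n\}
\]
has volume at least $\eta e^{-cn}$. If $r\ge2$, then for any given $R$ we can take $F\subset\{D\ge R\}$.
\end{proposition}

\begin{proof}
Up to a scalar, $v=\phi^{-1}v_i$ with $\phi\in\mathbf G(\Q)$. Put $\Lambda=\phi\Gamma_v\phi^{-1}$ and $\mathcal Y=P_i^1/\Lambda$, a space of finite volume. Define $T\in\mathfrak s$ by $2\rho_i(T)=1$ and $\alpha_j(T)=0$ for $j\ne i$. The map
\[
K\times\R\times\mathcal Y\to G/\Gamma_v,\qquad(k,\tau,p\Lambda)\mapsto k\exp(-\tau T)p\phi\Gamma_v,
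\]
sends $e^{-\tau}dk\,d\tau\,dp$ to Haar measure. In these coordinates $\|gv\|$ is a constant multiple of $e^{-\tau}$. If $a^nk\in k'\exp(\sigma)N$, then $a^n$ acts by
\begin{equation}\label{action}
(k,\tau,y)\mapsto(k',\ \tau-2\rho_i(\sigma),\ \ell y),\qquad\ell\in\exp\bigl(\sigma-2\rho_i(\sigma)T\bigr)N\subset P_i^1,
\end{equation}
where $\ell$ does not depend on $y$. By compactness of $K$, there are finitely many nonempty bounded open sets $I\times J\subset\R\times\mathcal Y$ such that, for each $k$, the image of $\{k\}\times I\times J$ lies in $\mathcal W$ for one of them.

Let $L$ be a large constant, to be chosen last. For large $n$, Lemma \ref{optimum} gives a point $Y_n=Y+O(L/n)$ on an edge with $2\rho_i(nY_n)=-L$. By Lemma \ref{edge}, the set
\[
\Xi_n=\{k:|\sigma(a^nk)-nY_n|\le C\}
\]
has measure $\gg_Le^{-cn}$. For $k\in\Xi_n$, the map \eqref{action} increases $\tau$ by $L+O(1)>0$. Since $j\mapsto\|a^jgv\|^2$ is convex, the inequalities in the definition of $\mathcal W_n$ follow.

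Each $\ell$ preserves the volume of $\mathcal Y$. So there is a compact set $\mathcal C\subset\mathcal Y$ with $\vol(\ell J\cap\mathcal C)\ge\frac12\vol J$ for all $\ell$ and $J$. Integrating over $\Xi_n$ and $I$ proves the first assertion.

Now let $r\ge2$, and let $\mathcal C_0\subset\mathcal Y$ be compact. We claim that for large $n$ and $k\in\Xi_n$, the volume of $\ell J\setminus\mathcal C_0$ exceeds a positive constant independent of $L$. Take $j\ne i$ with $\alpha_j(Y)\ne0$. Let $\mathbf L$ be the adjoint $\Q$-simple quotient of $\mathbf P_i$ that has $\alpha_j$ as a root. It is isotropic over $\Q$. Thus $\mathcal Y$ maps onto a finite union of noncompact irreducible arithmetic quotients of $\mathbf L(\R)^\circ$. By \eqref{mean}, some real root of $\mathbf L$ does not vanish on $Y$. So the image of $\ell$ in $\mathbf L(\R)$ has an eigenvalue tending to infinity with $n$, uniformly in $k\in\Xi_n$. By the Howe--Moore theorem \cite{HM}, the image of the measure $\vol|_{\ell J}$ equidistributes within these quotients. None of them is covered by the image of $\mathcal C_0$, which proves the claim. We may therefore choose $\mathcal C$ disjoint from $\mathcal C_0$ and independent of $L$, with $\vol(\ell J\cap\mathcal C)$ bounded below.

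By reduction theory for the Levi factor of $\mathbf P_i$, a point of $\mathcal C$ has the form $k_1\exp(-Z_1)p_1\phi_1\Lambda$. Here $k_1\in K\cap P_i$, $p_1\in P_0^1$, $\phi_1$ lies in a finite subset of $\mathbf P_i(\Q)$, $\rho_i(Z_1)=O(1)$, and $\alpha_j(Z_1)\ge-C$ for $j\ne i$. The vector $Z_1$ is bounded in terms of $\mathcal C$, and $|Z_1|$ is as large as we wish if $\mathcal C_0$ is large. For $L$ large in terms of $\mathcal C$, Lemma \ref{reduction}(i) shows that the endpoints $x=a^ng\Gamma$ satisfy
\[
Z(x)=\tau'T+Z_1+O(1),\qquad\tau'=\tau+L+O(1).
\]
If $T$ is parallel to $H'$, then $D(x)\ge|Z_1|-O(1)$, because $T$ is orthogonal to $\ker\rho_i$. Otherwise $D(x)\to\infty$ as $L\to\infty$. In both cases we can arrange $D(x)\ge R$.
\end{proof}

\section{The lower bounds of the dimensions}

\subsection{Concatenation}
A \emph{chain} is a sequence $y_{j+1}=a^{n_j}u_jy_j$ with $n_j\ge1$ and $|u_j|\le C_0$. Put $N_j=n_0+\dots+n_{j-1}$ and $C_1=C_0\theta/(\theta-1)$. The product
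\[
u=\cdots(a^{-N_2}u_2a^{N_2})(a^{-N_1}u_1a^{N_1})u_0
\]
converges and has $|u|\le C_1$. Summing a geometric series gives
\begin{equation}\label{shadow}
\operatorname{dist}(a^{N_j+l}uy_0,\ a^lu_jy_j)\le C_1\theta^{\,l-n_j}\qquad(0\le l\le n_j).
\end{equation}
For a finite chain, the orbit of $uy_0$ ends exactly at the last point. If two chains with the same $y_0$ and the same lengths first differ at step $j$, their products satisfy $d_{N_{j+1}}(u,u')\ge d_{n_j}(u_j,u_j')-2C_1$.

\begin{lemma}\label{moran}
Let $h\ge0$ and $F_R\subset X$ for integers $R\ge R_0$. Suppose that for each $R>R_0$, all large $n$ and every $y\in F_{R-1}\cup F_R$, we are given an $n$-separated set of at least $e^{(h-1/R)n}$ elements $u$ with $|u|\le C_0$ and $a^nuy\in F_R$. Call these steps of level $R$. Then every $y_0\in F_{R_0}$ is the origin of a family of chains made of such steps, whose products form a set with $\dim_a\ge h$. Along these chains the levels and the lengths $n_j$ tend to infinity, and $n_j=o(N_j)$.
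\end{lemma}

\begin{proof}
Fix a large length $n(R)\ge R$ for each level. Thin the given sets so that they have $\lceil e^{(h-2/R)n(R)}\rceil$ elements and separation greater than $2C_1+2$. Use each level so many times that $n_j=o(N_j)$, and choose the steps uniformly at random. An $N$-ball determines all steps completed by time $N$. So it contains the product with probability at most $e^{-hN+o(N)}$. The mass distribution principle finishes the proof.
\end{proof}

\begin{lemma}\label{steer}
Let $F\subset X$ be compact, let $F'\subset X$ have nonempty interior, and let $\eps>0$. For all large $l$ and every $y\in F$, there is $u$ with $|u|\le\eps$ and $a^luy\in F'$.
\end{lemma}

\begin{proof}
Cover $F$ by finitely many balls of small radius $\delta$. The map $a$ is mixing \cite{HM}. So for large $l$, each of these balls has a point that $a^l$ maps into a fixed ball well inside $F'$. If $y$ lies in the same $\delta$-ball, write that point as $quy$ with $q\in Q$ and $u\in U$ of size $O(\delta)$. Then $a^luy$ is within $O(\delta)$ of $a^lquy$.
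\end{proof}

The maps $u\mapsto a^{-l}ua^lu_0$ preserve $\dim_a$. By Lemma \ref{steer}, it is therefore enough to prove the lower bounds for all $x$ in some ball.

\subsection{Generic points}
Fix a closed ball $F\subset X$. Call a pair $(\mu,h)$ \emph{attainable} if the following holds for every neighbourhood $\mathcal O$ of $\mu$ in $\mathcal M(X)$, every $\eps>0$ and all large $n$: for each $y\in F$ there is an $n$-separated set of at least $e^{(h-\eps)n}$ elements $u$ with
\[
|u|\le\eps,\qquad a^nuy\in F,\qquad\Delta_{uy,n}\in\mathcal O .
\]

\begin{proposition}\label{attain}
The pair $(\mu,h^*(\mu))$ is attainable for every $\mu\in\mathcal M(X,a)$.
\end{proposition}

\begin{proof}
The attainable pairs form a closed set. Chains of two steps show that it is convex. By the ergodic decomposition of measures and of entropy, it suffices to treat ergodic probability measures and the zero measure.

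Put $B_n=\{qu:q\in Q,\ |q|\le1,\ d_n(u,e)\le1\}$. We first give a criterion. Suppose that for every $\mathcal O$ and $\eps$ there is a compact set $F'$ such that, for all large $n$, the set
\[
E_n=\{z\in F'\cap a^{-n}F':\Delta_{z,n}\in\mathcal O\}
\]
cannot be covered by $e^{(h-\eps)n}$ sets of the form $B_nz$. We claim that $(\mu,h)$ is attainable.

For small $\delta$, the part $E_n'$ of $E_n$ in one of finitely many $\delta$-balls still needs a fixed proportion of this number of sets. Use Lemma \ref{steer} to move $y\in F$ to a point $z$ of that ball in a fixed time. Write each point of $E_n'$ as $quz$ with $q,u$ of size $O(\delta)$. Its forward orbit stays within $O(\delta)$ of that of $uz$. Points whose $u$ lie in one $n$-ball lie in one set $B_nz'$. So for large $n$ these $u$ contain an $n$-separated set of $e^{(h-2\eps)n}$ elements. Return to $F$ in a fixed time by Lemma \ref{steer}. The products of these three-step chains prove the claim.

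Let $\mu$ be an ergodic probability measure. If $F'$ is large, then $\mu(E_n)\ge\frac12$ for large $n$. Apply Katok's entropy formula \cite{Kat} on the one-point compactification $\hat X$. For small $\delta$ and large $n$, it shows that $E_n$ cannot be covered by $e^{(h(\mu)-\eps/2)n}$ Bowen $(n,\delta)$-balls. Each $B_nz$ is covered by $O_\delta(1)$ such balls, so the criterion applies.

Let $\mu=0$. Apply Proposition \ref{excursion} to a set $\mathcal W$ on which $\|gv\|$ is very small. The orbit segments starting in $\mathcal W_n$ then avoid a prescribed compact subset of $X$. So the image of $\mathcal W_n$ in $X$ lies in $E_n$ for a suitable $F'$. The map $\mathcal W\to X$ has bounded multiplicity, hence $\vol E_n\gg_{\mathcal W}e^{-cn}$. Since $\vol(B_nz)\ll e^{-2\rho(H)n}$, the criterion holds with $h=2\rho(H)-c=h_\infty$.
\end{proof}

Apply Lemma \ref{moran} with $F_R=F$ and with neighbourhoods $\mathcal O$ shrinking to $\mu$ as $R\to\infty$. By \eqref{shadow} and $n_j=o(N_j)$, all the products lie in $G_\mu(y_0)$. This proves $\dim_aG_\mu(x)\ge h^*(\mu)$.

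\subsection{Divergent trajectories}
Assume $r\ge2$. We first show that a bounded unstable perturbation puts any orbit along a rational flat.

\begin{lemma}\label{flat}
For every $x\in X$ there are bounded elements $u\in U$ and $q\in Q$ such that
\[
ux=q\exp(-Z)m\phi\Gamma,
\]
where $Z\in\mathfrak s$ is dominant, $Z=Z(x)+O(1)$, $m\in M^1$, and $\phi$ lies in a fixed finite subset of $\mathbf G(\Q)$. Consequently
\begin{equation}\label{line}
Z(a^nux)=(Z-nH')^++O(1)\qquad(n\ge0).
\end{equation}
\end{lemma}

\begin{proof}
Start from \eqref{siegel}. The set of $g$ with $gk\in QP_0$ is open, dense and left $Q$-invariant, so it meets $U$. By compactness of $K$, we can write $u_1k=q_1p_1$ with bounded $u_1\in U$, $q_1\in Q$ and $p_1\in P_0$. Now $P_0=\exp(\mathfrak s)P_0^1$ and $\exp\mathfrak s\subset Q$. After bounded changes of $Z$ and $q_1$, we obtain
\[
u_1x=q_1\exp(-Z)m\nu\phi\Gamma,\qquad m\in M^1,\ \nu\in N_0,
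\]
with $Z$ dominant. By cocompactness we may take $m$ and $\nu$ bounded.

Since $\mathbf N_0(\Q)$ is dense in $N_0$, we can write $\nu=\nu'\gamma$, where $\nu'$ is as small as we please and $\gamma$ lies in a finite subset of $\mathbf N_0(\Q)$. The element $\nu''=\exp(-Z)m\nu'm^{-1}\exp(Z)$ is also small, because $Z$ is dominant. As $UQ$ is a neighbourhood of $Q$, we have $q_1\nu''=u_2^{-1}q$ with bounded $u_2$ and $q$. Take $u=u_2u_1$ and replace $\phi$ by $\gamma\phi$.

Finally $a^n\in\exp(nH')M^1$ and $a^nqa^{-n}$ is bounded. So \eqref{line} follows from Lemma \ref{reduction}(ii).
\end{proof}

Let $v_i^-=w_0v_i$, where $w_0\in\mathbf G(\Q)$ represents the longest element of $W_\Q$. The line $\R v_i^-$ is fixed by the parabolic subgroup opposite to $P_0$. On this line $M^1$ acts by $\pm1$ and $a$ acts by a contraction. Its orbit $\mathcal L\subset G/P_i$ under $Q$ is compact, and the unipotent radical of $Q$ acts trivially on $\mathcal L$.

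\begin{lemma}\label{link}
Let $R$ be large and $D(x)\ge R$. There is a chain with bounded $u_j$ and total length $O(|Z(x)|)$, along which $|Z|\gg R$, from $x$ to a point $g\Gamma$ such that, for some $v\in\mathcal V_i$,
\begin{equation}\label{entry}
|Z(g\Gamma)|\le CR,\qquad\|gv\|\le e^{-R},\qquad\R gv\in\mathcal L .
\end{equation}
\end{lemma}

\begin{proof}
Each step of the chain is given by Lemma \ref{flat}. Call a wall $\alpha_j=0$ of the dominant chamber \emph{transverse} if $\alpha_j(H')>0$. Call $y\in X$ \emph{lateral} if $Z(y)$ is within a fixed constant of a transverse wall. A lateral point has $D(y)\gg|Z(y)|$ when $|Z(y)|$ is large. Since the root system is irreducible, $\langle Z,H'\rangle\gg|Z|$ for all dominant $Z$. In particular $|Z-nH'|$ decreases as long as $Z-nH'$ is dominant.

From $x$, follow \eqref{line} until $Z-nH'$ first meets a transverse wall. Throughout this step $|Z|\ge D(x)-O(1)$, and we reach a lateral point.

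Suppose $y$ is lateral and $s=|Z(y)|>R$. Make a step of length $\lceil\eta s\rceil$, where $\eta>0$ is a small constant. It reduces $|Z|$ by $\gg\eta s$. It moves $Z$ by $O(\eta s)$, since $Z\mapsto Z^+$ is $1$-Lipschitz. So a further step of length $O(\eta s)$ reaches a transverse wall again. We arrive at a lateral point, and $|Z|$ has been multiplied by a factor in $[\frac12,1-\eta']$, for a constant $\eta'>0$. Repeating this, we reach a lateral point $y$ with $R/2\le|Z(y)|\le R$.

Now make a last step of length $n=C'R$ from $y$. Along it $|Z|\ge D(y)-O(1)\gg R$. It ends at $g\Gamma$ with $g=a^nq\exp(-Z)m\phi$. Let $v\in\mathcal V_i$ be proportional to $\phi^{-1}v_i^-$. Then $\R gv\in\mathcal L$, and $\|gv\|\ll e^{CR}\|a^nv_i^-\|$. This is at most $e^{-R}$ if the constant $C'$ is large.
\end{proof}

We now prove the lower bound in Theorem \ref{divergent}. For $\zeta\in\mathcal L$ we have $Q\zeta=Z_G(H)\zeta$, and $Z_G(H)$ normalizes $U$. Also $G=(QU)(UQ)$, since both factors are open and dense. Hence
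\[
QU\zeta=QUQ\zeta=G/P_i .
\]
By compactness there is an open set $\mathcal G$, relatively compact in $QU$, with $\mathcal G\zeta=G/P_i$ for all $\zeta\in\mathcal L$. Let $\mathcal G'\subset QU$ be a compact neighbourhood of its closure.

Fix a large integer $R$, and let $v$ run over representatives of $\Gamma\backslash\mathcal V_i$. The points $g\Gamma_v$ satisfying \eqref{entry} form a compact set. So there are finitely many such points $g_0\Gamma_v$ with the property that each $\mathcal G'g\Gamma_v$ contains one of the sets $\mathcal W=\mathcal Gg_0\Gamma_v$. Apply Proposition \ref{excursion} to each of these sets, with $R+C$ in place of $R$.

For $g\Gamma_v$ as in \eqref{entry}, the elements $qu\in\mathcal G'$ with $qug\Gamma_v\in\mathcal W_n$ have volume $\gg_Re^{-cn}$. Their components $u$ therefore contain an $n$-separated set of $\gg_Re^{h_\infty n}$ elements. The orbits of $ug\Gamma_v$ and $qug\Gamma_v$ stay a bounded distance apart. So $\|a^jugv\|\ll e^{-R}$ for $0\le j\le n$, which gives $|Z|\gg R$ along the orbit. For the same reason, $a^nug\Gamma$ lies in a compact set $F_R\subset\{D\ge R+1\}$ independent of $g$ and $n$. We may assume that $F_R$ contains a ball.

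From any $y\in F_{R-1}\cup F_R$, follow the chain of Lemma \ref{link}, whose length is bounded in terms of $R$, and then these excursions. Their length is at our disposal, so the total length can be any large $n$. The products are bounded independently of $R$. After thinning, they are steps of level $R$ for Lemma \ref{moran} with $h=h_\infty$, and $|Z|\gg R$ along them. By \eqref{shadow}, all the orbits produced by that lemma diverge. Hence $\dim_a\Div(x)\ge h_\infty$.

\section{The upper bound of the dimensions}

Fix a compact symmetric bi-$K$-invariant neighbourhood $\mathcal K$ of the identity that contains the unit ball of $U$. For an integer $t$, let $\nu_t$ be normalized Haar measure on $\mathcal Ka^t\mathcal K$. By the integration formula for the Cartan decomposition, this set has volume $\ll e^{2\rho(H)t}$. Put $\mathcal Af(x)=\int f(gx)\,d\nu_t(g)$. Let $g_1,g_2,\dots$ be independent with law $\nu_t$, and let $h_j=g_j\cdots g_1$.

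\begin{proposition}\label{walk}
Let $\eps>0$. For each large $t$ there is a compact set $F_0\subset X$ such that, for every compact $F$, all $y\in F$ and all $N$,
\[
\mathbb P(h_jy\notin F_0\text{ for }1\le j\le N)\ll_{t,F}e^{-(c-\eps)tN}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{reduction}(i) there is $R_t$ with the following property. If $\alpha_i(Z(g\Gamma))\ge R_t$, then one vector $v\in\mathcal V_i$ is the strict minimizer of $\|g'gv\|$ for $g'=e$ and for all $g'\in\operatorname{supp}\nu_t$. We treat the two cases of Lemma \ref{roots} separately.

\emph{Case (I).} Let $F_0=\{x:\max_i\alpha_i(Z(x))\le R_t\}$, a compact set, and let $\Omega=X\setminus F_0$. For $v\in\mathcal V_i$, let $\tilde\Omega_v\subset G/\Gamma_v$ be the set where $v$ is the strict minimizer. It injects into $X$. Let $\Omega_v$ be the part of its image where $\alpha_i(Z)\ge R_t$. A bounded number of the sets $\Omega_v$ cover $\Omega$.

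On $\Omega_v$, the function $\mathcal Af$ can be computed by lifting $f$ to $\tilde\Omega_v$ and applying $\mathcal A$ on $G/\Gamma_v$. Hence the norm of $1_{\Omega_v}\mathcal A$ on $L^2(X)$ is at most the norm of $\mathcal A$ on $L^2(G/\Gamma_v)$.

The form $\rho-\rho_i$ is the half-sum of the positive roots of a Levi subgroup, so it is $W$-conjugate to its negative. By \eqref{eigen}, the positive function $\|gv\|^{-1/2}$ on $G/\Gamma_v$ is thus an eigenfunction of both $\mathcal A$ and its adjoint, with eigenvalue $\int\varphi_{\rho-\rho_i}d\nu_t$. By Schur's test this eigenvalue bounds the norm. By \eqref{HC} and (I) it is $\ll t^Ce^{-ct}$. So $\|1_\Omega\mathcal A\|\le e^{-(c-\eps)t}$ for large $t$.

The probability to be estimated is $\mathcal A(1_\Omega\mathcal A)^N1(y)$. The functional $f\mapsto\mathcal Af(y)$ is bounded on $L^2(X)$, uniformly for $y\in F$, and the estimate follows.

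\emph{Case (II).} Perturb the $p_i$ so that $\alpha_i(Z_0)>0$ and $\max_\Pi(\rho-2p_i\rho_i)\le\beta+\eps/2$ for all $i$. Put $f_i=e^{2p_i\rho_i(Z(\cdot))}$ and $f=\sum_if_i$. The function $f$ is proper and bounded away from zero. There is $C_t$ with $\mathcal Af_i\le C_tf_i$.

If $f_i(x)\le C_t^{-1}e^{-ct}f(x)$, then $\mathcal Af_i(x)\le e^{-ct}f(x)$. Otherwise $2p_i\rho_i(Z(x))\ge\log f(x)-O_t(1)$, while $2p_j\rho_j(Z(x))\le\log f(x)$ for all $j$. In the expansion of $\alpha_i$ in the basis $(\rho_j)$, only the coefficient of $\rho_i$ is positive. Therefore
\[
\alpha_i(Z(x))\ge\alpha_i(Z_0)\log f(x)-O_t(1).
\]
Outside a compact set $F_0$, the right side exceeds $R_t$. Then \eqref{eigen} and \eqref{HC} give $\mathcal Af_i(x)\ll_\eps t^Ce^{-(c-\eps/2)t}f_i(x)$. For large $t$ we conclude that $\mathcal Af\le e^{-(c-\eps)t}f$ outside $F_0$. Iterating this inequality gives the estimate.
\end{proof}

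\begin{proposition}\label{cusp}
For every $\eps>0$ there is a compact set $F_1\subset X$ with the following property. If $F$ is compact and $y\in F$, then
\[
\{u:|u|\le1,\ a^juy\notin F_1\text{ for }1\le j\le n\}
\]
can be covered by $O_{\eps,F}(e^{(h_\infty+\eps)n})$ $n$-balls.
\end{proposition}

\begin{proof}
Apply Proposition \ref{walk} with $\eps/2$ and a large $t$, and put $F_1=\mathcal KF_0$. We may assume $n=Nt$. Let $\mathcal U$ be a maximal $n$-separated subset of the given set. For $u\in\mathcal U$ consider the event
\[
h_j\in\mathcal Ka^{jt}u\qquad(1\le j\le N).
\]
On this event $h_jy\notin F_0$ for $1\le j\le N$. The condition for $j=N$ shows that these events have bounded overlap.

We have $h_0=e\in\mathcal Ku$. If $h_{j-1}=\kappa a^{(j-1)t}u$ with $\kappa\in\mathcal K$, the $j$-th condition says that $g_j\in\mathcal Ka^t\kappa^{-1}$. This has probability at least $C^{-1}e^{-2\rho(H)t}$. Hence
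\[
\#\mathcal U\cdot C^{-N}e^{-2\rho(H)n}\ll_{t,F}e^{-(c-\eps/2)n}.
\]
It remains to choose $t$ with $C\le e^{\eps t/2}$.
\end{proof}

\begin{proposition}\label{cover}
For $\mu\in\mathcal M(X,a)$ and $\eps>0$, there is a neighbourhood $\mathcal O$ of $\mu$ in $\mathcal M(X)$ such that, for every $x$ and all large $n$, the set $\{u:|u|\le1,\ \Delta_{ux,n}\in\mathcal O\}$ can be covered by $e^{(h^*(\mu)+\eps)n}$ $n$-balls.
\end{proposition}

\begin{proof}
It suffices to obtain the exponent $h^*(\mu)+O(\eps)$. Choose a compact set $F\supset F_1$ with $\mu(\partial F)=0$ and $\mu(X\setminus F)<\eps$. Let $C_2$ satisfy $d_1\le C_2d$. Choose $\delta<1$ so small that, for $y\in F$ and $|u|\le C_2\delta$, the inequality $\operatorname{dist}(uy,y)\le\delta/2$ implies $|u|\le\delta$. Partition $\hat X$ into $\hat X\setminus F$ and finitely many subsets of $F$ of diameter less than $\delta/2$ with $\mu$-null boundaries.

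The invariant probability measure $\mu+(1-|\mu|)\delta_\infty$ on $\hat X$ has entropy $h(\mu)$. Fix $k$ such that its distribution of $k$-blocks has entropy less than $k(h(\mu)+\eps)$. If $\mathcal O$ is small and $n$ is large, the same bound holds for the empirical $k$-blocks of the orbit segments under consideration. By Bowen's counting lemma \cite{Bow}, these segments have at most $e^{(h(\mu)+2\eps)n}$ names with respect to the partition.

Fix a name. For $j=0,1,\dots$ in turn, cut the set of $u$ with this name into pieces of $d_j$-diameter at most $\delta$. If the symbol at time $j+1$ lies in $F$, no cutting is needed at that time, by the choice of $\delta$. Consider instead a maximal run of $l$ times outside $F$. It multiplies the number of pieces by at most $C^l$, where $C$ does not depend on $\delta$. By Proposition \ref{cusp}, it also multiplies this number by at most $C_3e^{(h_\infty+\eps)l}$, where $C_3$ depends on $\eps$, $F$ and $\delta$. For an initial run the constant depends on $x$ as well.

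Choose $L$ with $C_3\le e^{\eps L}$. Use the second bound for the initial run and for runs of length at least $L$, and the first bound for the other runs. The latter lie in the closure of $\bigcup_{j\le L}a^jF\setminus F$, a compact set of $\mu$-measure less than $\eps$. If $\mathcal O$ is small, their total length is at most $2\eps n$, and the total length of all runs is at most $(1-|\mu|+2\eps)n$. So each name gives at most $e^{((1-|\mu|)h_\infty+O(\eps))n}$ pieces for large $n$.
\end{proof}

Summing over $n$, and covering $U$ by countably many unit balls, we get
\begin{equation}\label{io}
\dim_a\{u\in U:\Delta_{ux,n}\in\mathcal O\text{ for infinitely many }n\}\le h^*(\mu)+\eps .
\end{equation}
Any subset of $\mathcal M(X,a)$ is covered by countably many such neighbourhoods of its points. Hence, for every $s\ge0$,
\begin{equation}\label{upper}
\dim_a\{u\in U:(\Delta_{ux,n})\text{ has a limit point $\mu$ with }h^*(\mu)\le s\}\le s .
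\end{equation}
In particular $\dim_aG_\mu(x)\le h^*(\mu)$ and $\dim_a\Div(x)\le h_\infty$. Together with Section 4, this proves Theorems \ref{generic} and \ref{divergent}.

\section{Applications}

\subsection{Entropy and escape of mass}

\begin{proof}[Proof of Theorem \ref{escape}]
Take an open $\mathcal O$ as in \eqref{io}. For large $n$ it contains $\mu_n$. Theorem \ref{generic} then gives $h(\mu_n)=\dim_aG_{\mu_n}(x)\le h^*(\mu)+\eps$.

For sharpness, fix $\eps>0$ and a convex neighbourhood $\mathcal O$ of $\mu$. Form all chains from the steps given by Proposition \ref{attain}, for a smaller neighbourhood and one large length. As in Lemma \ref{moran}, their products form a nonempty set of dimension at least $h^*(\mu)-2\eps$. By \eqref{shadow} the corresponding orbits are bounded, and their limit measures are invariant probability measures in $\mathcal O$. By \eqref{upper}, one of these measures has entropy at least $h^*(\mu)-3\eps$. Now let $\eps$ and $\mathcal O$ shrink.
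\end{proof}

\subsection{Statistics that ignore the time spent in the cusp}
Let $\mu$ be an invariant probability measure. Consider the set of $u$ for which every limit point of $(\Delta_{ux,n})$ is a nonzero multiple of $\mu$. By Theorem \ref{generic} and \eqref{upper}, its dimension is
\[
\sup_{0<p\le1}h^*(p\mu)=\max\{h_\infty,h(\mu)\}.
\]
The Gauss map crosses a whole cusp excursion in one step, so it records statistics of this kind. The formula is thus the counterpart of the one in \cite{FLM}, with $h_\infty$ in the role of the convergence exponent.

\subsection{Singular matrices}
Let $\mathbf G=\mathrm{SL}_d$. The type $A$ argument in Lemma \ref{roots}, together with \eqref{dual}, shows that the maximum in \eqref{hinf} is attained for $i=1$, and that $c=\max_s\xi_1(s)(H)$. The function $\xi_1$ is affine between consecutive integers, and $\xi_1(k)=\omega_k$. So $c=\max_k\omega_k(H)$, which is the sum of the positive entries of $H$.

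For $m\times n$ matrices, $H$ has $m$ entries $\frac n{m+n}$ and $n$ entries $-\frac m{m+n}$. For $(m,n)\ne(1,1)$, Theorem \ref{divergent} gives a new proof of the formula $mn-\frac{mn}{m+n}$ of \cite{KKLM,DFSU}.

\begin{proof}[Proof of Theorem \ref{symmetric}]
Take $\mathbf G=\mathrm{Sp}_{2n}$, $\Gamma=\mathrm{Sp}_{2n}(\Z)$ and $H=\frac12\operatorname{diag}(I_n,-I_n)$. Then $U$ is the space of symmetric matrices, and $\dim_a$ is Hausdorff dimension. The natural map from $X$ to $\mathrm{SL}_{2n}(\R)/\mathrm{SL}_{2n}(\Z)$ is proper. So by Dani's correspondence \cite{Dani}, the singular symmetric matrices form the set $\Div(\Gamma)$.

In standard coordinates, $\Pi=[-\frac12,\frac12]^n$, $\rho=(n,n-1,\dots,1)$, and $\rho_i(Y)$ is proportional to $Y_1+\dots+Y_i$. If $Y\in\Pi$ and $\rho_i(Y)=0$, then
\[
\rho(H)-\rho(Y)=\sum_{k=1}^n(n+1-k)\bigl(\tfrac12-Y_k\bigr)\ge\frac{(n+1-i)\,i}2\ge\frac n2 .
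\]
Equality holds for $i=1$ and $Y=(0,\frac12,\dots,\frac12)$. Hence $h_\infty=\frac{n(n+1)}2-\frac n2=\frac{n^2}2$, and Theorem \ref{divergent} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bor} A. Borel, Introduction aux groupes arithm\'etiques. Hermann, Paris, 1969.
\bibitem{BT} A. Borel and J. Tits, Groupes r\'eductifs. Publ. Math. IH\'ES \textbf{27} (1965).
\bibitem{Bow} R. Bowen, Topological entropy for noncompact sets. Trans. Amer. Math. Soc. \textbf{184} (1973).
\bibitem{Che} Y. Cheung, Hausdorff dimension of the set of singular pairs. Ann. of Math. \textbf{173} (2011).
\bibitem{CC} Y. Cheung and N. Chevallier, Hausdorff dimension of singular vectors. Duke Math. J. \textbf{165} (2016).
\bibitem{Dani} S. G. Dani, Divergent trajectories of flows on homogeneous spaces and Diophantine approximation. J. Reine Angew. Math. \textbf{359} (1985).
\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, A variational principle in the parametric geometry of numbers. Adv. Math. \textbf{437} (2024).
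\bibitem{EK} M. Einsiedler and S. Kadyrov, Entropy and escape of mass for $\mathrm{SL}_3(\Z)\backslash\mathrm{SL}_3(\R)$. Israel J. Math. \textbf{190} (2012).
\bibitem{EKP} M. Einsiedler, S. Kadyrov and A. Pohl, Escape of mass and entropy for diagonal flows in real rank one situations. Israel J. Math. \textbf{210} (2015).
\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, The distribution of closed geodesics on the modular surface, and Duke's theorem. Enseign. Math. \textbf{58} (2012).
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. Ann. of Math. \textbf{147} (1998).
\bibitem{FJLR} A. H. Fan, T. Jordan, L. M. Liao and M. Rams, Multifractal analysis for expanding interval maps with infinitely many branches. Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{FLM} A. H. Fan, M. T. Li and J. H. Ma, Generic points of shift-invariant measures in the countable symbolic space. arXiv preprint, 2016.
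\bibitem{FLP} A. H. Fan, L. M. Liao and J. Peyri\`ere, Generic points in systems of specification and Banach valued Birkhoff ergodic average. Discrete Contin. Dyn. Syst. \textbf{21} (2008).
\bibitem{GV} R. Gangolli and V. S. Varadarajan, Harmonic analysis of spherical functions on real reductive groups. Springer, 1988.
\bibitem{GS} L. Guan and R. Shi, Hausdorff dimension of divergent trajectories on homogeneous spaces. Compos. Math. \textbf{156} (2020).
\bibitem{Herz} C. Herz, Sur le ph\'enom\`ene de Kunze--Stein. C. R. Acad. Sci. Paris \textbf{271} (1970).
\bibitem{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations. J. Funct. Anal. \textbf{32} (1979).
\bibitem{ITV} G. Iommi, M. Todd and A. Velozo, Escape of entropy for countable Markov shifts. Adv. Math. \textbf{405} (2022).
\bibitem{Kad} S. Kadyrov, Entropy and escape of mass for Hilbert modular spaces. J. Lie Theory \textbf{22} (2012).
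\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. Margulis, Singular systems of linear forms and non-escape of mass in the space of lattices. J. Anal. Math. \textbf{133} (2017).
\bibitem{KP} S. Kadyrov and A. Pohl, Amount of failure of upper-semicontinuity of entropy in non-compact rank-one situations, and Hausdorff dimension. Ergodic Theory Dynam. Systems \textbf{37} (2017).
\bibitem{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. Publ. Math. IH\'ES \textbf{51} (1980).
\bibitem{KM} D. Kleinbock and G. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces. Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996).
\bibitem{LSST} L. Liao, R. Shi, O. Solan and N. Tamam, Hausdorff dimension of weighted singular vectors in $\R^2$. J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem{Mor} R. Mor, Bounding entropy for one-parameter diagonal flows on $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$ using linear functionals; Upper bounds for the entropy in the cusp for one-parameter diagonal flows on $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$. arXiv preprints.
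\bibitem{PS} C.-E. Pfister and W. G. Sullivan, On the topological entropy of saturated sets. Ergodic Theory Dynam. Systems \textbf{27} (2007).
\bibitem{Sol} O. Solan, Parametric geometry of numbers with general flow. arXiv preprint, 2021.
\end{thebibliography}
\end{document}
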